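# Strictly local, interacting and asymptotically complete massless quantum field theories in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Haag–Kastler nets on two-dimensional Minkowski space that are massless, interacting and asymptotically complete, and in which the vacuum is cyclic for the algebra of every double cone. Earlier models with the first three properties were only known to be wedge-local. We obtain a family of nets for each simply laced Dynkin diagram with at least two vertices. The simplest has the S-matrix proposed for the flow from the tricritical to the critical Ising model. The proof uses explicit pointlike fields, whose spectral series we show to converge with polynomial growth.

## 1. Introduction

### Previous results

Dybalski and Tanimoto [DT] gave the first massless relativistic theories that are interacting and asymptotically complete, in the sense of Buchholz's collision theory for waves [Bu]. Their scattering operator is $e^{i\kappa M^2}$, where $M$ is the mass operator. Their observables are localized in unbounded wedges, and they left open whether such a theory can be strictly local. The main related results are the following.

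* Many more wedge-local massless models were found by Tanimoto [T1] and by Bischoff and Tanimoto [BT1, BT2]; see also [LST]. For the models built from inner symmetries, [T1] determines the strictly local part and finds that its S-matrix is trivial. Strict locality of the other models of [T1] was left open.
* Strictly local interacting models with factorizing S-matrix exist in the massive case, at least for sufficiently large double cones [L, AL, T2]. The proofs use modular nuclearity or the split property for wedges, and rely on the mass gap.
* Form factors for Zamolodchikov's massless flow [Z] were computed in [DMS, HDT], without a proof of convergence. For massive models, Kozlowski [K] proved convergence of the spacelike two-point series of the sinh-Gordon model. Bostelmann and Cadamuro [BC] obtained closed local operators from form factors in the Ising model.

To my knowledge, no strictly local, interacting and asymptotically complete massless theory was previously known to exist.

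### The result

Let $G$ be one of the Dynkin diagrams $A_n$ $(n\ge2)$, $D_n$, $E_6$, $E_7$, $E_8$. We use only two of its properties:

* $G$ is bipartite, with vertex set $V=V_R\sqcup V_L$.
* Its adjacency matrix has norm $1\le\|G\|<2$.

Choose a number $\kappa_{vv'}>0$ for each edge $\{v,v'\}$.

For each $v\in V$ take a copy of the fermionic Fock space over $L^2(\mathbb R_+,dp)$. Let $\mathcal K$ be their ordinary tensor product, with vacuum $\Omega$. Let $\mathcal H=\mathcal H_R\otimes\mathcal H_L\subset\mathcal K$ be the subspace on which each species $v$ has even particle number.

Let $P_R$ and $P_L$ be the sums of the momenta $p$ of the particles with species in $V_R$ and $V_L$. Translations act by
$$U(\mathbf x)=e^{i(x^0-x^1)P_R+i(x^0+x^1)P_L},$$
so the Hamiltonian is $H=P_R+P_L$. Boosts dilate the momenta of $V_R$ and $V_L$ by inverse factors. Let $S$ be multiplication by
$$S(p)=\prod_{\text{edges }\{v,v'\}}\ \prod_{j,l}\varphi\big(\kappa_{vv'}\,p^v_j\,p^{v'}_l\big),\qquad \varphi(s)=\frac{1+is}{1-is}.$$

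**Theorem.** *There is a Poincaré covariant local net $O\mapsto\mathcal A(O)$ of von Neumann algebras on $\mathcal H$, with positive energy and unique vacuum $\Omega$, such that:*

1. *$\Omega$ is cyclic for $\mathcal A(O)$ for every double cone $O$, however small.*
2. *The net satisfies Haag duality and the Bisognano–Wichmann property.*
3. *The net is asymptotically complete with respect to massless waves, and its scattering operator is $S$. In particular, it is interacting.*

For $G=A_2$, $S$ is the S-matrix of [Z]. If the edge has coupling $2\kappa$, then $M^2=4P_RP_L$ and $|\arctan s-s|\le s^3/3$ give
$$|S-e^{i\kappa M^2}|\le \kappa^3M^6/12 .$$
Thus, for the chiral Ising net, a correction of order $M^6$ turns the S-matrix of [DT] into that of a strictly local theory. We do not decide whether the models of [DT] themselves are strictly local.

### Method and credit

The wedge algebras in §2 follow Tanimoto's construction [T1]. In §3 we define a quadratic form localized at a point. Its building block $f$ is, up to normalization, the minimal form factor of [DMS]. Its expression as a sum over charges $\pm1$ is modelled on the sinh-Gordon formulas of [BL, BK]. The plan of affiliating form factor solutions with intersections of wedge algebras comes from [BC]. Bounding the terms by a Coulomb gas is in the spirit of [K].

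The main new steps are two estimates. The Coulomb gas is stable when $\|G\|<2$ (§4), a condition familiar from the thermodynamic Bethe ansatz [RTV]. The individual terms are not square integrable at small momenta, and we recover the cancellation between them from a Pfaffian (§5). A standard argument of modular theory then shows that convergence on the vacuum vector alone is enough (§6).

Scalar products are antilinear in the first argument. The letters $C,c$ denote positive constants that depend only on $G$ and the couplings.

## 2. Wedge algebras and scattering

Write $\mathcal W=\{x^1>|x^0|\}$, $\mathcal W'=-\mathcal W$ and $\alpha_{\mathbf x}=\operatorname{Ad}U(\mathbf x)$. A *Borchers triple* $(\mathcal M,U,\Omega)$ consists of a von Neumann algebra, a positive energy representation of the translations, and an invariant vector. One requires that $\alpha_{\mathbf x}(\mathcal M)\subset\mathcal M$ for $\mathbf x\in\mathcal W$ and that $\Omega$ be cyclic and separating for $\mathcal M$.

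Let $z_v^*,z_v$ be the creation and annihilation operators of species $v$. For $h\in L^2(\mathbb R)$ define the bounded operator
$$\psi_v(h)=\int_0^\infty\big(h(p)z_v^*(p)+h(-p)z_v(p)\big)\,dp .$$
Then $\{\psi_v(h'),\psi_v(h)\}=\int_{\mathbb R}h'(-p)h(p)\,dp$, and fields of different species commute.

Let $\mathcal T_\pm$ consist of the functions $h(p)=\int e^{ipt}\check h(t)\,dt$ with $\check h\in C_c^\infty(\mathbb R_\pm)$. They are entire and decay rapidly in the closed half-plane $\overline{\mathbb C_\pm}$. Let $\mathcal B_R^\pm$ be the von Neumann algebra on $\mathcal H_R$ generated by the bilinears $\psi_v(h)\psi_v(h')$ with $v\in V_R$ and $h,h'\in\mathcal T_\pm$. Define $\mathcal B_L^\pm$ likewise. These are the half-line algebras of tensor powers of the Virasoro net with central charge $1/2$.

We use three standard results.

* **(C)** [BGL, GF] For either chirality, the vacuum is cyclic for $\mathcal B^\pm$, we have $(\mathcal B^+)'=\mathcal B^-$, and the modular group of $\mathcal B^\pm$ acts by dilation of the light ray by $e^{\mp2\pi t}$.
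* **(B)** [Bo] For a Borchers triple, $\operatorname{Ad}\Delta^{it}$ acts on the translations as a Lorentz boost.
* **(T)** [Ta, Theorem IX.4.2] Let $\mathcal M_0\subset\mathcal M$ be a von Neumann subalgebra invariant under the modular group of $(\mathcal M,\Omega)$. Then that group restricts to the modular group of $\mathcal M_0$. Moreover, every $B\in\mathcal M$ with $B\Omega\in\overline{\mathcal M_0\Omega}$ belongs to $\mathcal M_0$.

Define
$$\mathcal M=(\mathcal B_R^-\otimes1)\vee S(1\otimes\mathcal B_L^+)S^*,\qquad \mathcal N=S(\mathcal B_R^+\otimes1)S^*\vee(1\otimes\mathcal B_L^-).$$
Let $\mathcal P_{\mathcal M}\subset\mathcal M$ and $\mathcal P_{\mathcal N}\subset\mathcal N$ be the weakly dense unital $*$-algebras generated by the corresponding bilinears. Their elements are polynomials in the operators
$$\psi_v(h)\quad(h\in\mathcal T_-),\qquad S\psi_v(h)S^*\quad(h\in\mathcal T_+),\qquad v\in V.\tag{1}$$

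We recall the scattering theory of [DT, §2]. The spaces of waves are $\ker P_L=\mathcal H_R\otimes\Omega$ and $\ker P_R=\Omega\otimes\mathcal H_L$. For $B\in\mathcal M$ and $B'\in\mathcal M'$, averages of their translates along $(t,\pm t)$ converge at large positive or negative times to asymptotic fields $B^{\rm out}_+$, $B^{\rm in}_-$, $B'^{\,\rm in}_+$, $B'^{\,\rm out}_-$. The scattering states are $B^{\rm out}_+B'^{\,\rm out}_-\Omega$ and $B'^{\,\rm in}_+B^{\rm in}_-\Omega$. Each depends only, and continuously, on the two waves obtained by projecting $B\Omega$ and $B'\Omega$. Asymptotic completeness means that both families are total. The scattering operator maps each outgoing state to the incoming state with the same waves.

**Proposition 1.** *$(\mathcal M,U,\Omega)$ is a Borchers triple, its modular group consists of the boosts, and $\mathcal M'=\mathcal N$. It is asymptotically complete with scattering operator $S$.*

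*Proof.* The unitary $S$ commutes with the Poincaré group. Hence $\mathcal P_{\mathcal M}$ is mapped into itself by boosts and by translations in $\mathcal W$. The same holds for $\mathcal P_{\mathcal N}$ and $\mathcal W'$. Also, $S=1$ on both spaces of waves, so
$$(B_1\otimes1)\,S(1\otimes B_2)S^*\,\Omega=B_1\Omega\otimes B_2\Omega .$$
Therefore $\Omega$ is cyclic for $\mathcal M$, and likewise for $\mathcal N$.

To see that $\mathcal M$ and $\mathcal N$ commute, it suffices by symmetry to compare $\mathcal B_R^-\otimes1$ with $S(\mathcal B_R^+\otimes1)S^*$. Fix the momenta $q$ of all left movers. Since $\varphi(-s)=\overline{\varphi(s)}$ for real $s$, we have $S\psi_v(h)S^*=\psi_v(\varphi_{v,q}h)$ for $v\in V_R$. Here $\varphi_{v,q}(p)$ is a finite product of factors $\varphi(\kappa q_jp)$, so it is bounded and holomorphic in $\mathbb C_+$. For $h\in\mathcal T_+$ and $h'\in\mathcal T_-$, Cauchy's theorem gives $\int h'(-p)\varphi_{v,q}(p)h(p)\,dp=0$. Thus the bilinears commute, and we have a Borchers triple.

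Let $\mathcal M_R$ consist of the elements of $\mathcal M$ that commute with all $e^{itP_L}$. By (B), it is invariant under the modular group. Its restriction to $\mathcal H_R\otimes\Omega$ is faithful, contains $\mathcal B_R^-$, and commutes with $\mathcal B_R^+$. So $\mathcal M_R=\mathcal B_R^-\otimes1$ by (C). In the same way, $S(1\otimes\mathcal B_L^+)S^*$ is invariant. By (T) and (C), the modular group acts on both subalgebras by the same boosts. They generate $\mathcal M$, so $\Delta^{it}$ is the boost group. Applying (T) to $\mathcal N\subset\mathcal M'$ gives $\mathcal N=\mathcal M'$.

Each of the four algebras that generate $\mathcal M$ and $\mathcal N$ is pointwise fixed by the relevant lightlike translations, so its elements are their own asymptotic fields. The outgoing and incoming states of waves $\Psi_R,\Psi_L$ are therefore $\Psi_R\otimes\Psi_L$ and $S(\Psi_R\otimes\Psi_L)$. ∎

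For a double cone $O=(\mathcal W+\mathbf a)\cap(\mathcal W'+\mathbf b)$, put
$$\mathcal A(O)=\alpha_{\mathbf a}(\mathcal M)\cap\alpha_{\mathbf b}(\mathcal N).\tag{2}$$
This net is isotonous, local and Poincaré covariant. The rest of the paper shows that these intersections are large.

## 3. A quadratic form localized at the origin

### 3.1 Four functions

For $s\in\mathbb C\setminus[0,\infty)$ set
$$\ell(s)=-\frac1{2\pi}\int_{\mathbb R}\frac{\log(1-se^t)}{\cosh t}\,dt,\qquad f=e^{\ell},$$
$$f_{+-}=f_{-+}=f,\qquad f_{++}(s)=(1-is)f(s),\qquad f_{--}(s)=(1+is)f(s).$$

**Lemma 2.** *Let $\epsilon,\eta\in\{\pm1\}$.*

*(a) The function $\ell$ continues holomorphically from $0<\arg s<2\pi$ to $-\pi/4\le\arg s\le9\pi/4$, and there $|\ell(s)|\le C\log(1+|s|^{1/2})$. In particular, the $f_{\epsilon\eta}$ are polynomially bounded there and tend to $1$ as $s\to0$. For $s>0$, the number $f_{\epsilon\eta}(s+i0)$ has a logarithm of modulus at most $C\sqrt s$.*

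*(b) $f_{+\eta}(s)\,f_{-\eta}(-s)=1$ for $s\in\mathbb C_+$.*

*(c) $f_{\epsilon\eta}(s+i0)=\varphi(s)\,f_{\epsilon\eta}(s-i0)$ for $s>0$.*

*(d) For $s>0$,*
$$\log|f_{\epsilon\eta}(s+i0)|=\frac{\epsilon\eta}{2\pi}\int_{\mathbb R}\frac{\log|1+\epsilon\eta\,se^t|}{\cosh t}\,dt .$$

*Proof.* The function $\mu(\omega)=\log(1+e^\omega)$ is holomorphic for $|\operatorname{Im}\omega|<\pi$. With $s=e^\zeta$, the numerator in the definition of $\ell$ is $\mu(\zeta-i\pi+t)$.

(a) Move the contour to $\operatorname{Im}t=\pm\pi/3$ where needed, so that $|\operatorname{Im}(\zeta-i\pi+t)|\le11\pi/12$. This gives the continuation. On the contour we have $|\cosh t|\ge c\cosh(\operatorname{Re}t)$ and
$$|\mu(\zeta-i\pi+t)|\le C\log\big(1+|s|e^{\operatorname{Re}t}\big)\le C\big(1+e^{\operatorname{Re}t/2}\big)\log\big(1+|s|^{1/2}\big).$$
Integration gives the bound.

(b) Integrate $\mu(\zeta-i\pi/2+t)/\sinh t$ around the strip $|\operatorname{Im}t|\le\pi/2$. The residue at $t=0$ gives $\ell(s)+\ell(-s)=-\mu(\zeta-i\pi/2)$. That is,
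$$f(s)f(-s)(1-is)=1\qquad(s\in\mathbb C_+),\tag{3}$$
which is (b) for both values of $\eta$.

(c) Divide (3) at $s+i0$ by (3) at $-s+i0$.

(d) For $\epsilon\eta=-1$, take the real part of $\ell$ and let $\arg s\downarrow0$, using monotone convergence. For $\epsilon\eta=1$, (3) gives $|f_{\epsilon\epsilon}(s+i0)|=1/f(-s)$. ∎

### 3.2 The weight

For each $v\in V$ take $n_v\ge0$ pairs of variables $(x^v_1,y^v_1),\dots,(x^v_{n_v},y^v_{n_v})$. Give each $x$ the charge $+1$ and each $y$ the charge $-1$. We also list all variables as $k_1,\dots,k_N$, with species $v_j$ and charges $\epsilon_j$. Write $j\sim l$ if $v_j$ and $v_l$ are adjacent, and then put $\kappa_{jl}=\kappa_{v_jv_l}$.

Fix a vertex $v_0$ and an even integer $r\ge2$. Define
$$\Pi=\sum_{j:\,v_j=v_0}\epsilon_jk_j^{\,r},\qquad W=\Pi\prod_{j<l,\ j\sim l}f_{\epsilon_j\epsilon_l}(\kappa_{jl}k_jk_l).$$
The product of two points of $\mathbb C_+$, or of two points of $\mathbb C_-$, never lies in $[0,\infty)$. So $W$ is holomorphic on $\mathbb C_+^N$ and on $\mathbb C_-^N$. By Lemma 2(a), it has continuous, polynomially bounded extensions $W^+$ and $W^-$ to the two closures.

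For real nonzero arguments these have two further properties. First, let $W_\circ$ denote $W$ with the pair $(x_1^v,y_1^v)$ deleted. Then
$$W^+=W^+_\circ\ \text{ if }x_1^v=-y_1^v>0,\qquad W^-=W^-_\circ\ \text{ if }x_1^v=-y_1^v<0.\tag{4}$$
Indeed, the pair drops out of $\Pi$ because $r$ is even. It drops out of the product by Lemma 2(b) and continuity, since $xk\in\mathbb C_+$ when $\pm x>0$ and $k\in\mathbb C_\pm$.

Second, let $p$ be the list of positive variables and $-q$ the list of negative ones. Lemma 2(c) gives
$$W^+=S(p)\,\overline{S(q)}\;W^- .\tag{5}$$

### 3.3 The form

Call a smooth function on $(\mathbb R\setminus\{0\})^N$, or on one orthant, *admissible* if each derivative $\prod_j(k_j\partial_j)^{m_j}$ of it stays bounded after multiplication by any polynomial. By Lemma 2(a) and Cauchy's estimates, multiplication by $W^\pm$ preserves admissibility.

We normalize wave functions by $(z(p)\Psi)(p_1,\dots)=\Psi(p,p_1,\dots)$. Then
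$$\|\Psi\|^2=\sum_{\mathbf N}\frac1{\mathbf N!}\int|\Psi|^2,$$
where $\mathbf N=(N_v)$ lists the particle numbers and $\mathbf N!=\prod_vN_v!$. Let $\mathcal D\subset\mathcal K$ be the space of finite-particle vectors with admissible wave functions. It is invariant under $S$, $S^*$, the translations and the operators (1).

For $\Psi,\Psi'\in\mathcal D$, let $\Xi=\Xi_{\Psi,\Psi'}$ be the family of admissible functions, antisymmetric in the variables of each species, determined by
$$\Xi(p_1,\dots,p_m,-q_{m'},\dots,-q_1)=\overline{\Psi(p_1,\dots,p_m)}\;\Psi'(q_1,\dots,q_{m'})\qquad(p_j,q_j>0).$$
Only one species is displayed. The same ordering convention applies to each.

On $(\mathbb R\setminus\{0\})^2$ define the distribution
$$\Gamma(x,y)=\frac1{2\pi i}\,\frac1{x+y+i0}+1_{x>0}\,\delta(x+y)=\frac1{2\pi i}\,\frac1{x+y-i0}-1_{x<0}\,\delta(x+y).\tag{6}$$
Our quadratic form is
$$\Phi(\Psi,\Psi')=\sum_{\mathbf n}\frac1{\mathbf n!}\int\prod_{v,j}\Gamma(x^v_j,y^v_j)\;W^+\;\Xi_{\Psi,\Psi'}(x_1,y_1,x_2,y_2,\dots)\,dx\,dy .\tag{7}$$

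The sum is finite. To see that each term is well defined, use the rapidities $\theta_j=\log|k_j|$ on each orthant. An admissible function multiplied by $\prod_j|k_j|^{1/2}$ is a Schwartz function of the rapidities. The kernel $|xy|^{1/2}\Gamma(x,y)$ is a constant multiple of $1/\cosh\frac{\theta-\theta'}2$ or of $1/\sinh\frac{\theta-\theta'\pm i0}2$. So (7) pairs a tensor product of tempered convolution kernels with a Schwartz function. In particular, we may integrate over any one variable first.

**Proposition 3.** *If $\chi$ is one of the operators (1), then $\Phi(\chi^*\Psi,\Psi')=\Phi(\Psi,\chi\Psi')$ for all $\Psi,\Psi'\in\mathcal D$.*

*Proof.* We display only the variables $k=(k_1,\dots,k_{2n})$ of the species $v$ of $\chi$. The usual formulas for $z_v$ and $z_v^*$ give
$$\big(\Xi_{\psi_v(h)^*\Psi,\Psi'}-\Xi_{\Psi,\psi_v(h)\Psi'}\big)(k)=\int_{\mathbb R}\operatorname{sgn}(t)\,h(t)\,\Xi(t,k)\,dt+\sum_{j=1}^{2n}(-1)^{j-1}h(-k_j)\,\Xi(\dots,\widehat{k_j},\dots),\tag{8}$$
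where the hat marks an omitted variable. The terms with $t>0$ or $k_j>0$ come from $\psi_v(h)^*\Psi$, and the others from $\psi_v(h)\Psi'$.

Insert (8) into (7). By symmetry under permutations of the pairs, the sum over $j$ can be replaced by
$$n\,h(-x_1)\,\Xi(y_1,x_2,y_2,\dots)-n\,h(-y_1)\,\Xi(x_1,x_2,y_2,\dots).\tag{9}$$

Suppose $h\in\mathcal T_-$. As a function of $x_1$, the product $h(-x_1)W^+$ is holomorphic in $\mathbb C_+$. It is continuous and rapidly decreasing on the closure. Its integral against $(x_1+y_1+i0)^{-1}$ therefore vanishes. The same holds for $h(-y_1)W^+$ as a function of $y_1$. The first formula in (6), together with (4), gives
$$\int h(-x_1)\Gamma(x_1,y_1)W^+dx_1=1_{y_1<0}\,h(y_1)W^+_\circ,$$
$$\int h(-y_1)\Gamma(x_1,y_1)W^+dy_1=1_{x_1>0}\,h(x_1)W^+_\circ .$$
After integration over the first pair, (9) thus contributes
$$-n\,W^+_\circ\int\operatorname{sgn}(t)\,h(t)\,\Xi(t,x_2,y_2,\dots)\,dt .$$
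Because $n/n!=1/(n-1)!$, this cancels the integral term of (8) with $n-1$ pairs. This proves the claim for $\chi=\psi_v(h)$.

Now suppose $h\in\mathcal T_+$. By (5), the form $\Phi^-(\Psi,\Psi')=\Phi(S\Psi,S\Psi')$ is given by (7) with $W^-$ in place of $W^+$. Close the contours in $\mathbb C_-$ and use the second formula in (6). The two integrals become
$$-1_{y_1>0}\,h(y_1)W^-_\circ\qquad\text{and}\qquad-1_{x_1<0}\,h(x_1)W^-_\circ ,$$
so the same cancellation occurs. Hence $\Phi^-(\psi_v(h)^*\Psi,\Psi')=\Phi^-(\Psi,\psi_v(h)\Psi')$. This is the claim for $\chi=S\psi_v(h)S^*$. ∎

### 3.4 Vacuum form factors

Taking $\Psi'=\Omega$ in (7) and antisymmetrizing, we obtain
$$\Phi(\Psi,\Omega)=\sum_{\mathbf N}\frac1{\mathbf N!}\int\overline\Psi\,F,\qquad F(p)=\sum_{\epsilon}\operatorname{sgn}(\epsilon)\;W^+\prod_{v}\det\Big[\frac1{2\pi i\,(x^v_j+y^v_l)}\Big]_{j,l}.\tag{10}$$
The sum runs over the assignments $\epsilon$ of charges to the positive momenta $p$ that are neutral in each species. The $x^v_j$ and $y^v_l$ are the momenta of species $v$ with charges $+1$ and $-1$. The sign is that of the permutation that puts each species in the order $x_1,y_1,x_2,y_2,\dots$. There are at most $2^N$ terms, and $F=0$ unless every $N_v$ is even.

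For positive $p,x,y$ we have $W^+(-p)=W^-(p)=\overline{S(p)}\,W^+(p)$ and $\Gamma(-x,-y)=-\Gamma(x,y)$. Reversing $2n$ variables gives the sign $(-1)^n$. Therefore
$$\Phi(\Omega,\Psi)=\sum_{\mathbf N}\frac1{\mathbf N!}\int\overline{\widetilde F}\,\Psi,\qquad \widetilde F=S\,\overline F .\tag{11}$$

Suppose finally that only species of the same chirality as $v_0$ are present. Then $W=\Pi=\sum_j\big((x^{v_0}_j)^r-(y^{v_0}_j)^r\big)$. Since $\Gamma$ is symmetric on the positive quadrant, antisymmetrization kills each summand as soon as a second pair is present. The only nonzero component of this kind has two particles, both of species $v_0$:
$$F(p,p')=\frac1{\pi i}\,\frac{p^r-p'^{\,r}}{p+p'} .\tag{12}$$

## 4. Stability of the Coulomb gas

A *neutral family* $X$ is a finite list of rapidities $\theta_j\in\mathbb R$ with charges $\epsilon_j=\pm1$ summing to zero. Write $|X|$ for its length. Throughout this section $u=\pi\lambda/2$. Put
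$$\rho(\lambda)=\sum_je^{i\lambda\theta_j},\qquad\nu(\lambda)=\sum_j\epsilon_je^{i\lambda\theta_j},$$
$$Q(X)=\int_0^\infty\frac{\sinh^2u\;|\rho|^2+\cosh^2u\;|\nu|^2}{\lambda\,\sinh(\pi\lambda)\,\cosh u}\,d\lambda .$$
The integral is finite because $\nu(0)=0$. Let $x_j$ and $y_l$ be the numbers $e^\theta$ with charges $+1$ and $-1$. For neutral families $X,X'$ and $\kappa>0$, define
$$D(X)=\Big|\det\Big[\frac{\sqrt{x_jy_l}}{x_j+y_l}\Big]\Big|,\qquad J_\kappa(X,X')=\sum_{j,l}\log\big|f_{\epsilon_j\epsilon'_l}(\kappa e^{\theta_j+\theta'_l}+i0)\big| .$$

**Lemma 4.**

*(a) If $1/\sqrt2\le\tau<1$, then $D(X)\le C_\tau^{|X|}\,e^{-\tau^2Q(X)/2}$, where $C_\tau$ depends only on $\tau$.*

*(b) $|J_\kappa(X,X')|\le\frac12\sqrt{Q(X)\,Q(X')}$.*

*(c) If $X$ consists of two opposite charges at distance $d$, then $Q(X)\le C(1+d)$.*

*(d) If $m$ points of $X$ lie in an interval of length $\Lambda\ge1$, then $Q(X)\ge c\,m^2/\Lambda$.*

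*Proof.* For $0\le\beta\le\pi$ put
$$L_\beta(\theta)=\log\big|2\sinh\tfrac{\theta+i\beta}2\big|=\tfrac12\log(2\cosh\theta-2\cos\beta).$$
This is increasing in $\beta$. Recall the classical formula
$$\log\cosh\frac\zeta2=\int_0^\infty\frac{1-\cos\lambda\zeta}{\lambda\sinh\pi\lambda}\,d\lambda\qquad(|\operatorname{Im}\zeta|<\pi).$$
For $\beta>0$ it yields
$$L_\beta(\theta)=\log2+\int_0^\infty\frac{1-\cosh((\pi-\beta)\lambda)\cos\lambda\theta}{\lambda\sinh\pi\lambda}\,d\lambda .$$
Define
$$I_\beta(X,X')=-\sum_{\epsilon_j=\epsilon'_l}L_\beta(\theta_j-\theta'_l)+\sum_{\epsilon_j\ne\epsilon'_l}L_\pi(\theta_j-\theta'_l).$$
The constant terms cancel by neutrality. With $\tau=1-\beta/\pi$ and $\beta>0$, we obtain
$$I_\beta(X,X')=\operatorname{Re}\int_0^\infty\frac{\sinh^2(\tau u)\,\rho\,\overline{\rho'}+\cosh^2(\tau u)\,\nu\,\overline{\nu'}}{\lambda\sinh\pi\lambda}\,d\lambda .\tag{13}$$

(a) We regularize the repulsion of equal charges, as in Onsager's proof of electrostatic stability. Cauchy's determinant formula and $L_0\le L_\beta$ give
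$$2\log D(X)=\sum_{j\ne l,\ \epsilon_j=\epsilon_l}L_0(\theta_j-\theta_l)-\sum_{\epsilon_j\ne\epsilon_l}L_\pi(\theta_j-\theta_l)\le-I_\beta(X,X)-|X|\,L_\beta(0).$$
For $n\ge1$, the coefficient of $u^{2n}/(2n)!$ in both $\sinh^2\tau u$ and $\cosh^2\tau u$ is $\frac12(4\tau^2)^n$. Since $2\tau^2\ge1$, this is at least $2n\tau^2$, which is at least $1$. Hence
$$\cosh^2\tau u\ge\cosh u,\qquad\sinh^2\tau u\ge\tau^2u\sinh u\ge\tau^2\,\frac{\sinh^2u}{\cosh u}.$$
By (13), $I_\beta(X,X)\ge\tau^2Q(X)$.

(b) Let $X'_t$ have rapidities $-\theta'_l-t-\log\kappa$ and charges $-\epsilon'_l$. In Lemma 2(d), substitute
$$\log|1-e^\vartheta|=\vartheta/2+L_0(\vartheta),\qquad\log(1+e^\vartheta)=\vartheta/2+L_\pi(\vartheta).$$
The linear terms cancel by neutrality. By monotone convergence in each remaining term,
$$J_\kappa(X,X')=\lim_{\beta\downarrow0}\frac1{2\pi}\int_{\mathbb R}\frac{I_\beta(X,X'_t)}{\cosh t}\,dt .$$
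Insert (13). The dependence on $t$ is a factor $e^{i\lambda t}$, and
$$\frac1{2\pi}\int_{\mathbb R}\frac{e^{i\lambda t}}{\cosh t}\,dt=\frac1{2\cosh u}.$$
The moduli $|\rho'|$ and $|\nu'|$ are the same for $X'_t$ as for $X'$. The claim follows from $\tau\le1$ and the Cauchy–Schwarz inequality.

(c) Here $|\rho|\le2$ and $|\nu|\le\min(2,\lambda d)$. In $Q$, the weight of $|\rho|^2$ is integrable, and the weight of $|\nu|^2$ is at most $1/(\pi\lambda^2)$.

(d) The weight of $|\rho|^2$ is bounded below on $(0,1]$. Therefore
$$Q(X)\ge c\int_0^1(1-\lambda)|\rho|^2\,d\lambda=c\sum_{j,l}\frac{1-\cos(\theta_j-\theta_l)}{(\theta_j-\theta_l)^2}\ge c'\,\#\{(j,l):|\theta_j-\theta_l|\le1\},$$
where the quotient is read as $1/2$ when $\theta_j=\theta_l$. Divide the given interval into at most $2\Lambda$ pieces of length at most $1$. By Cauchy–Schwarz, the number of such pairs is at least $m^2/(2\Lambda)$. ∎

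**Corollary 5.** *There is $\gamma>0$ such that, for any neutral families $(X_v)_{v\in V}$ with $N$ points in total,*
$$\prod_vD(X_v)\prod_{\text{edges }\{v,v'\}}e^{J_{\kappa_{vv'}}(X_v,X_{v'})}\le C^N\exp\Big(-\gamma\sum_vQ(X_v)\Big).$$

*Proof.* By the definition of the norm of the adjacency matrix,
$$\sum_{\text{edges }\{v,v'\}}\sqrt{Q(X_v)Q(X_{v'})}\le\tfrac12\|G\|\sum_vQ(X_v).$$
Since $\|G\|<2$, we can choose $\tau\in[1/\sqrt2,1)$ with $\gamma=\tau^2/2-\|G\|/4>0$. Now apply Lemma 4(a) and (b). ∎

## 5. Convergence of the spectral series

**Proposition 6.** *Let $E\ge1$, $N\ge2$ and $\Lambda=2\log(EN)$. For $N$ particles of any species, with momenta $p_j\in(0,E]$,*
$$|F(p)|\prod_{j=1}^N\sqrt{p_j}\;\le\;E^r\,C^N\prod_{j=1}^N(p_j/E)^{c/\Lambda}.$$

*Proof.* Note that $\Lambda\ge\max(1,\log N)$. For $|\omega|=1$, let $F_\omega$ be given by (10) with $\Pi$ replaced by $e^{\omega\Pi/E^r}$. This factor has modulus at most $e^N$. Since
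$$F=\frac{E^r}{2\pi i}\oint F_\omega\,\frac{d\omega}{\omega^2},$$
it suffices to prove the bound for $F_\omega$ without the factor $E^r$.

Fix a species $v$ and fix the charges of all other species. Let $T$ be $\prod_j\sqrt{p_j}$ times the remaining sum in $F_\omega$, which runs over the charges of species $v$. Put
$$p_0=Ee^{-\Lambda}=\frac1{EN^2},\qquad Q'=\sum_{v'\ne v}Q(X_{v'}),\qquad Y=Q'+\frac{m^2}\Lambda,$$
where $m$ is the number of momenta of species $v$ in $[p_0,E]$. We prove two bounds on $T$ and interpolate between them.

*Step 1: a bound with no decay at small momenta.* Apply Corollary 5 to each term of $T$, and Lemma 4(d) to species $v$. This gives
$$|T|\le C^Ne^{-c_1Y}.\tag{14}$$

*Step 2: a bound with decay at small momenta.* A particle of species $v$, with momentum $p$ and charge $\epsilon$, contributes the factor
$$w_\epsilon(p)=e^{\delta_{vv_0}\,\epsilon\,\omega\,(p/E)^r}\prod_{l:\ v_l\text{ adjacent to }v}f_{\epsilon\epsilon_l}(\kappa_{vv_l}\,p\,p_l+i0).$$
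The sum over the charges of species $v$ is the antisymmetrization of a product of two-variable kernels. It is therefore a Pfaffian:
$$T=T'\,\operatorname{Pf}\big[K(p_j,p_l)\big]_{v_j=v_l=v},\qquad K(p,p')=\frac{\sqrt{pp'}}{2\pi i\,(p+p')}\big(w_+(p)w_-(p')-w_-(p)w_+(p')\big).$$
Here $T'$ collects the factors that do not involve species $v$. Corollary 5, with $X_v$ empty, gives $|T'|\le C^N$.

By Lemma 2(a), $w_\epsilon(p)$ has a logarithm of modulus at most $CN\sqrt{pE}=C\sqrt{p/p_0}$. Hence
$$|w_\epsilon(p)-1|\le C\sqrt{p/p_0}\quad\text{and}\quad\big|\log|w_\epsilon(p)|\big|\le C\qquad(p\le p_0).\tag{15}$$

For $p\in[p_0,E]$, consider the neutral family with charge $\epsilon$ at $\log p$ and charge $-\epsilon$ at $\log p_0$. Lemma 4(b) and (c) give
$$\log|w_\epsilon(p)\,w_{-\epsilon}(p_0)|\le2+C\sqrt{\Lambda Q'}.$$
Put $A(p)=\max(1,|w_+(p)|,|w_-(p)|)$. Combining the last estimate with (15), we get
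$$\sum_{j:\,v_j=v}\log A(p_j)\le CN+Cm\sqrt{\Lambda Q'}\le CN+C\Lambda Y.\tag{16}$$

For $p\le p'\le E$ we have
$$|w_+(p)w_-(p')-w_-(p)w_+(p')|\le C\,A(p)A(p')\sqrt{p'/p_0}.$$
This is trivial if $p'\ge p_0$, and follows from (15) otherwise. Also $\sqrt{pp'}/(p+p')\le(p/p')^{1/4}$. Therefore
$$|K(p,p')|\le C\,A(p)A(p')\,(p/p_0)^{1/4}(p'/p_0)^{1/4}.$$

The Pfaffian has at most $N^N\le e^{\Lambda N}$ terms, and each momentum of species $v$ occurs exactly once in each term. Using (16) and $E/p_0=e^\Lambda$, we conclude that
$$|T|\le e^{C_1\Lambda(N+Y)}\prod_{j:\,v_j=v}(p_j/E)^{1/4}.\tag{17}$$

*Step 3: interpolation.* Let $c_2=\min\big(\tfrac12,\tfrac{c_1}{2C_1}\big)$ and $\vartheta=c_2/\Lambda\le\frac12$. Multiply the power $1-\vartheta$ of (14) by the power $\vartheta$ of (17). The coefficient of $Y$ in the exponent is at most $-c_1/2+C_1c_2\le0$. So
$$|T|\le C^N\prod_{j:\,v_j=v}(p_j/E)^{c_2/(4\Lambda)}.$$
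Summing over the charges of the other species costs a factor of at most $2^N$. This bounds $|F_\omega|\prod_j\sqrt{p_j}$ for each choice of $v$. The geometric mean of these $|V|$ bounds proves the proposition with $c=c_2/(4|V|)$. ∎

**Corollary 7.** *For $E\ge1$,*
$$\sum_{\mathbf N}\frac1{\mathbf N!}\int_{\sum_jp_j\le E}|F(p)|^2\,dp\le C\,E^{2r+C}.$$

*Proof.* The vacuum component of $F$ is zero. We have
$$\int_0^E(p/E)^{2c/\Lambda}\,\frac{dp}p=\frac\Lambda{2c},\qquad\sum_{\sum_vN_v=N}\frac1{\mathbf N!}=\frac{|V|^N}{N!}.$$
By Proposition 6, the series is at most
$$E^{2r}\sum_{N\ge2}\frac{(C\log(EN))^N}{N!}\le E^{2r}\sum_{N\ge2}\frac{(2C\log E)^N+(2C\log N)^N}{N!}\le E^{2r}\big(E^{2C}+C'\big).\qquad∎$$

## 6. The local algebras

For real $g\in C_c^\infty(\mathbb R^2)$, the operator $\hat g=\int g(\mathbf x)U(\mathbf x)\,d^2\mathbf x$ multiplies wave functions by a function that decays faster than any power of $H$. By Corollary 7 and $|\widetilde F|=|F|$, both
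$$\xi_g=\hat gF\qquad\text{and}\qquad\tilde\xi_g=\hat g\widetilde F$$
are vectors in $\mathcal H$.

**Proposition 8.** *If $g$ is supported in the double cone $O$, there is a closed operator affiliated with $\mathcal A(O)$ that maps $\Omega$ to $\xi_g$. In particular, $\xi_g\in\overline{\mathcal A(O)\Omega}$.*

*Proof.* In the notation of (2), Proposition 1 gives
$$\mathcal C:=\mathcal A(O)'=\alpha_{\mathbf a}(\mathcal N)\vee\alpha_{\mathbf b}(\mathcal M).$$
The vacuum is cyclic for $\mathcal C$.

Let $B$ lie in the $*$-algebra generated by $\alpha_{\mathbf a}(\mathcal P_{\mathcal N})$ and $\alpha_{\mathbf b}(\mathcal P_{\mathcal M})$. For $\mathbf x\in O$ we have $\mathbf a-\mathbf x\in\mathcal W'$ and $\mathbf b-\mathbf x\in\mathcal W$. So $\alpha_{-\mathbf x}(B)$ is a polynomial in the operators (1). Repeated use of Proposition 3 gives
$$\Phi\big(U(-\mathbf x)B^*\Omega,\Omega\big)=\Phi\big(\Omega,U(-\mathbf x)B\Omega\big).$$
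By (10) and (11), each side is a finite sum of absolutely convergent integrals. Integrating against $g(\mathbf x)$, we obtain
$$\langle\Omega,B\xi_g\rangle=\langle\tilde\xi_g,B\Omega\rangle .$$
Both sides are weakly continuous in $B$, so the identity holds for all $B\in\mathcal C$. Taking $B=B_1^*B_2$ gives
$$\langle B_1\Omega,B_2\xi_g\rangle=\langle B_1\tilde\xi_g,B_2\Omega\rangle\qquad(B_1,B_2\in\mathcal C).$$

Hence $B\Omega\mapsto B\xi_g$ is a well-defined operator on the dense domain $\mathcal C\Omega$, and its adjoint is densely defined. Its closure $Z$ commutes with the unitaries of $\mathcal C$, so $Z$ is affiliated with $\mathcal A(O)$. The bounded operators $Z_n=Z\,1_{[0,n]}(|Z|)$ belong to $\mathcal A(O)$, and $Z_n\Omega\to Z\Omega=\xi_g$. ∎

### Proof of the Theorem

Let $O$ be a double cone. After a translation we may assume $O\subset\mathcal W$. Let $\mathcal A_0$ be the union of the algebras $\mathcal A(O_1)$ over double cones with $\overline{O_1}\subset O$. It is a $*$-subalgebra of $\mathcal A(O)$. Put $\mathcal L=\overline{\mathcal A_0\Omega}$. We show that $\mathcal L=\mathcal H$.

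*The space $\mathcal L$ is Poincaré invariant.* This is the Reeh–Schlieder argument. Let $B\in\mathcal A_0$ and $\Psi\perp\mathcal L$. The functions $\langle\Psi,U(\mathbf x)B\Omega\rangle$ and $\langle\Psi,\Delta^{it}B\Omega\rangle$ vanish near the origin, because $\Delta^{it}$ is a boost. The first is the boundary value of a holomorphic function in the forward tube. The second is the boundary value of a holomorphic function in a strip, since $B\in\mathcal M$. So both vanish identically.

*The space $\mathcal L$ contains the two-particle space of each species $v_0$.* Choose a real $g\in C_c^\infty(O)$ with $\int g\ne0$. By Proposition 8, $\xi_g\in\mathcal L$ for every even $r\ge2$. Translation invariance implies that $\mathcal L$ is invariant under all bounded Borel functions of $(P_R,P_L)$. In particular, it is invariant under the projection onto the waves with the chirality of $v_0$. By (12), $\mathcal L$ contains the two-particle vectors
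$$b(p+p')\,\hat g(p+p')\,\frac{p^r-p'^{\,r}}{p+p'},\qquad r=2,4,6,\dots,$$
for every bounded Borel function $b$. Here $\hat g$ is restricted to the relevant light ray in momentum space, where it is analytic and not identically zero.

Let $\Psi\in L^2(\mathbb R_+^2)$ be antisymmetric and orthogonal to all these vectors. By antisymmetry, for almost every $s>0$,
$$\int_0^s\overline{\Psi(p,s-p)}\;p^r\,dp=0\qquad(r=2,4,6,\dots).$$
These powers are total in $L^2(0,s)$, so $\Psi=0$.

*Cyclicity.* Let
$$\mathcal M_0=\Big(\bigcup_t\Delta^{it}\mathcal A_0\Delta^{-it}\Big)''\subset\mathcal M .$$
This algebra is invariant under the modular group and leaves $\mathcal L$ invariant. Hence $\overline{\mathcal M_0\Omega}=\mathcal L$. Each bilinear generator of $\mathcal M$ maps $\Omega$ to a multiple of $\Omega$ plus a two-particle vector of a single species, and so into $\mathcal L$. By (T), each generator belongs to $\mathcal M_0$. Thus $\mathcal M_0=\mathcal M$ and $\mathcal L=\mathcal H$. This proves assertion 1.

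*Duality.* Since $\mathcal M_0=\mathcal M$, the local algebras in $\mathcal W$ generate $\mathcal M$. The local algebras in $\mathcal W'$ generate a boost-invariant subalgebra of $\mathcal N$ with cyclic vector $\Omega$, so they generate $\mathcal N$ by (T). Haag duality now follows from (2), and the Bisognano–Wichmann property from Proposition 1. This proves assertion 2.

*Scattering.* By assertion 1, operators localized in a double cone in $\mathcal W$, or in $\mathcal W'$, create dense sets of waves of both chiralities. So the scattering states of Proposition 1 are limits of states built from strictly local operators, as in [Bu]. Both the incoming and the outgoing states are total in $\mathcal H$, and the scattering operator is $S$. It is not a multiple of the identity, because $S(p)$ is not constant on the sector with two particles at each end of an edge. This proves assertion 3. ∎
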